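\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\dv}{div}

\title[Almost sure local well-posedness for 3D gravity water waves]{Almost sure local well-posedness for 3D gravity water waves down to the Lipschitz threshold}
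\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study periodic three-dimensional gravity water waves of infinite depth, released from rest with a Gaussian random surface of arbitrary size. We prove almost sure local well-posedness whenever the surface has regularity $\sigma>\frac32$. This is the whole range in which the velocity field is better than Lipschitz, and it reaches half a derivative below the scaling critical space $H^2$. The proof is a Nash--Moser iteration that adds the random modes in independent blocks. Its main ingredients are an $L^\infty$ estimate for the linearized flow, which loses half a derivative, and a normal form with frozen coefficients, which gains half a derivative. Both need only H\"older bounds on the background.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns an incompressible, irrotational fluid that moves under gravity and occupies the region
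\[
 \Omega(t)=\{(x,y)\in\bT^2\times\bR: y<\eta(t,x)\},\qquad \bT=\bR/2\pi\bZ .
\]
For a function $f$ on $\bT^2$, let $\tilde f$ be the bounded harmonic function in $\Omega$ with $\tilde f(x,\eta(x))=f(x)$, and let
\[
 Gf=G(\eta)f=(\partial_y\tilde f-\nabla\eta\cdot\nabla_x\tilde f)|_{y=\eta}
\]
be the Dirichlet--Neumann operator. The velocity is $v=\nabla_{x,y}\tilde\psi$, and its trace on the surface has horizontal and vertical components $V$ and $B$. With the gravitational constant normalized to one, the equations of motion in the form due to Zakharov~\cite{Za} and Craig--Sulem~\cite{CS} are
\begin{equation}\label{ww}
 \left\{\begin{aligned}
 \partial_t\eta&=G\psi,\\
 \partial_t\psi&=-\eta-\tfrac12(|V|^2+B^2)+B\,G\psi .
 \end{aligned}\right.
\end{equation}
On $\bR^2$ this system is preserved by the scaling
\[
 (\eta,\psi)(t,x)\mapsto\bigl(\lambda^{-1}\eta,\lambda^{-\frac32}\psi\bigr)(\lambda^{\frac12}t,\lambda x),
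\]
so the critical Sobolev space for the surface is $\dot H^2$. The velocity is half a derivative rougher than the surface. A Lipschitz velocity therefore corresponds to $\eta\in C^{3/2}$.

Our aim is to solve \eqref{ww} for random surfaces that do not belong to $H^2$. We show that for Gaussian data the Sobolev scaling is no obstruction, and that it is enough to have more than $\frac32$ derivatives.

\medskip

Local well-posedness for large Sobolev data in three dimensions is due to Wu~\cite{Wu}. Lannes~\cite{La} treated finite depth by a Nash--Moser scheme. In terms of the surface regularity $\eta\in H^\sigma$, Alazard--Burq--Zuily reached $\sigma>\frac52$ by energy estimates~\cite{ABZ1} and $\sigma>\frac52-\frac1{12}$ by Strichartz estimates~\cite{ABZ2}, and Ai~\cite{Ai} improved this to $\sigma>\frac52-\frac15$. For two-dimensional fluids, Ai--Ifrim--Tataru~\cite{AIT} showed that normal forms lower the threshold further, even for large data. A low regularity local theory in dimensions three and higher is part of the recent work of Ifrim--Pineau--Tataru~\cite{IPT}. The Lipschitz norm of the velocity and the $C^{3/2}$ norm of the surface are the quantities in the pointwise continuation criterion of Ifrim--Pineau--Tataru--Taylor~\cite{IPTT}. These H\"older norms are not propagated, however. Already the linearization at the rest state loses half a derivative in H\"older spaces, see~\cite{ABZ3}.

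\medskip

The use of random data to pass below a deterministic threshold goes back to Bourgain~\cite{B94,B96} and Burq--Tzvetkov~\cite{BT}. Their arguments split the solution into a free wave and a smoother remainder, which is not possible for a quasilinear equation. For a derivative wave equation, Bringmann~\cite{Br} replaced the free waves by linear evolutions adapted to the lower frequencies, and used the independence of the different frequency blocks. The random averaging operators of Deng--Nahmod--Yue~\cite{DNY} are related. Water waves with random data have been studied by Deng--Ionescu--Pusateri~\cite{DIP} and Berti--Grande--Maspero--Staffilani~\cite{BGMS}. Those papers treat long times for small, smooth data in two dimensions.

\subsection{The random initial data}

Let $\{g_k\}_{k\in\bZ^2}$ be independent standard complex Gaussian random variables. Given $\sigma\in\bR$ and coefficients with
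\begin{equation}\label{ck}
 |c_k|\le C_*\langle k\rangle^{-1-\sigma},
\end{equation}
we define
\begin{equation}\label{data}
 \eta^\omega=\operatorname{Re}\sum_{k\in\bZ^2}g_k(\omega)c_ke^{ik\cdot x},\qquad
 \eta^\omega_{\le R}=\operatorname{Re}\sum_{|k|\le R}g_k(\omega)c_ke^{ik\cdot x}.
\end{equation}
The constant $C_*$ is arbitrary. Almost surely $\eta^\omega_{\le R}\to\eta^\omega$ in $C^{\sigma'}$ for every $0<\sigma'<\sigma$. If equality holds in \eqref{ck}, then almost surely $\eta^\omega\notin H^\sigma$.

\subsection{Main result}

\begin{theorem}\label{thm}
Let $\frac32<\sigma'<\sigma$ and let $\eta^\omega$ be given by \eqref{ck}--\eqref{data}. For almost every $\omega$ there exist $T>0$ and $R_0$ with the following properties.
\begin{enumerate}
\item[(i)] For every integer $R\ge R_0$, the system \eqref{ww} has a unique smooth solution $(\eta_R,\psi_R)$ on $[-T,T]$ with initial data $(\eta^\omega_{\le R},0)$.
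\item[(ii)] As $R\to\infty$, these solutions converge uniformly to a classical solution $(\eta,\psi)$ of \eqref{ww} with initial data $(\eta^\omega,0)$, and
\[
 \sup_{|t|\le T}\Bigl(\|\eta_R-\eta\|_{C^{\sigma'}}+\|(V_R,B_R)-(V,B)\|_{C^{\sigma'-1/2}}\Bigr)\to0 .
\]
\end{enumerate}
\end{theorem}

For $\frac32<\sigma<2$ the data are supercritical. Compared with the energy method, the theorem gains the full derivative that is lost in the Sobolev embedding on $\bT^2$. The H\"older regularity of the data also persists, up to an arbitrarily small loss.

\begin{remark}
The rough solution is unique in the sense of (ii), as the limit of the whole sequence of smooth solutions. We do not prove uniqueness among all solutions with the same H\"older regularity, and we make no claim for $\sigma\le\frac32$.
\end{remark}

\begin{remark}
The fluid starts from rest, as in the classical Cauchy--Poisson problem. An independent Gaussian $\psi(0)$ would not be natural here, because $V=\nabla\psi-B\nabla\eta$ would then be a full derivative rougher than $\eta$.
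\end{remark}

We now describe the proof. Suppose that we have an approximate solution built from the modes below a frequency close to $N$. We add the next block of modes by solving the linearized equation around it. As in~\cite{Br}, this block is independent of the background. The increment is therefore conditionally Gaussian, and the energy estimate alone shows that it has pointwise size $\fe\approx N^{-\sigma}$. It produces a quadratic error of size $N^{3/2}\fe^2$, which has to be corrected deterministically at the next step. The energy estimate and Sobolev embedding bound that correction by $N\cdot N^{3/2}\fe^2$. This is below the Lipschitz level $N^{-3/2}$ only if $\sigma>2$.

We improve each of the two factors by $N^{1/2}$. First, a wave of frequency $N$ travels only a distance $N^{-1/2}$ relative to the fluid particles. Local energy estimates on discs of that radius reduce the Sobolev loss from $N$ to $N^{1/2}$ (Proposition~\ref{prop:lin}). Second, gravity waves have no three-wave resonances. This fact underlies the use of normal forms~\cite{Sh} in the small data theory~\cite{GMS,Wu2} and in~\cite{AIT}. It remains true on the tangent plane at each point of a large wave. We use it to reduce the error from $N^{3/2}\fe^2$ to $N\fe^2$ (Proposition~\ref{prop:nf}). The correction then has size $N^{3/2}\fe^2$, which is smaller than $\fe$ exactly when $\sigma>\frac32$.

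\medskip

\noindent{\it Organization of the paper.} Section~\ref{sec:prelim} contains notation, elliptic estimates and variation formulas. In Section~\ref{sec:frame} we define the norms and prove the estimates for the linearized equation. The normal form is constructed in Section~\ref{sec:bil}, and the probabilistic estimate is in Section~\ref{sec:as}. We prove Theorem~\ref{thm} in Section~\ref{sec:proof}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\sigma=\frac32+2\delta$. We fix $K\ge2$ and a number $\ve>0$ that is sufficiently small in terms of $\sigma$ and $\sigma'$. Implicit constants may depend on these parameters and on $C_*$. They do not depend on $\omega$, on the time $T\le1$, or on the large frequency parameter $N$. We set
\[
 \Lambda=N^{1+\ve/2},\qquad N_+=N^{1+\ve}.
\]

Let $P_{\le\mu}$ have a smooth radial symbol $\varphi(\xi/\mu)$, where $\varphi=1$ for $|\xi|\le1$ and $\varphi=0$ for $|\xi|\ge2$. For $\mu\le\frac12$ it is the projection onto constants. For dyadic $\mu\ge1$ we put $P_\mu=P_{\le\mu}-P_{\le\mu/2}$ and $f_\mu=P_\mu f$. We denote by $k_s$ the periodization of $s^{-2}\langle x/s\rangle^{-3}$.

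For $N\le\Lambda'\le N_+$, a function is \emph{$\Lambda'$-regular} if $\|\nabla^jf\|_{L^\infty}\le C_j(\Lambda')^{j+C}$ for all $j$, with $C$ independent of $j$. \emph{Regular} means $N_+$-regular. A function is \emph{negligible} if $\|\nabla^jf\|_{L^\infty}\le C_{j,m}N^{-m}$ for all $j$ and $m$. For time-dependent functions these bounds are uniform in time. The $\Lambda'$-regular functions are closed under products and derivatives. If $f$ is one of them, then $f-P_{\le\Lambda'N^{\ve/2}}f$ is negligible. We write
\[
 a\la b\qquad\text{if}\qquad a\le CN^{C_0\ve}b+C_mN^{-m}\quad\text{for every }m,
\]
where $C_0$ depends only on $\sigma$. All quantities to which we apply this notation are bounded by a power of $N$, so such inequalities may be multiplied. Regular functions satisfy Bernstein's inequalities at frequency $N$, with $\la$ in place of $\lesssim$.

\subsection{Elliptic estimates}
We flatten the domain by setting $f^*(x,z)=\tilde f(x,\eta(x)+z)$ for $z<0$. Gradients of functions of $(x,z)$ are taken in all three variables. If $\Phi$ is any extension of $\phi$ with $\nabla\Phi\in L^2$, then
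\begin{equation}\label{weak}
 \langle Gf,\phi\rangle=\iint_{z<0}A\nabla f^*\cdot\nabla\Phi,\qquad
 A=A(q)=\begin{pmatrix}I&-q\\-q^{T}&1+|q|^2\end{pmatrix},\qquad q=\nabla\eta .
\end{equation}
We also use the operator
\[
 \cD f=\partial_y\tilde f|_{y=\eta}=\frac{Gf+\nabla\eta\cdot\nabla f}{1+|\nabla\eta|^2}.
\]
For a constant vector $q$, the operators that correspond to $G$ and $\cD$ are the multipliers $G_q$ and $\cD_q$ with symbols
\[
 \lambda(\xi)=\sqrt{(1+|q|^2)|\xi|^2-(q\cdot\xi)^2},\qquad \beta(\xi)=\frac{\lambda(\xi)+iq\cdot\xi}{1+|q|^2},
\]
and the extension operator is $e^{z\cD_q}$.

\begin{lemma}\label{lem:ell}
Let $\|\eta\|_{C^{3/2+\ve}}\le2K$.
\begin{enumerate}
\item[(i)] Let $0<\gamma\le\frac12+\ve$, and let $w$ be the bounded solution of $\Delta w=f+\dv\mathbf f$ in $\Omega$ with boundary value $w_0$. Then
\[
 \|\nabla w\|_{C^\gamma(\Omega)}\lesssim_\gamma\|\nabla w_0\|_{C^\gamma}+\|e^{-y/2}f\|_{L^\infty(\Omega)}+\|e^{-y/2}\mathbf f\|_{C^\gamma(\Omega)} .
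\]
If $f$ and $\mathbf f$ vanish, the same bound holds for $e^{-y/2}\nabla w$.
\item[(ii)] The function $p_0=\tilde\eta-y$ satisfies $-\partial_yp_0\sim1$ in $\overline\Omega$, and $\iint|z||\nabla f^*|^2\lesssim\|f\|_{L^2}^2$.
\item[(iii)] If $f$ has frequencies $\lesssim\mu$, where $\mu\ge1$, then
\[
 |\nabla f^*(x,z)|\lesssim e^{z/4}s^{-1}(k_s*|f|)(x),\qquad s=\mu^{-1}+|z| .
\]
\item[(iv)] Suppose that $\eta$ has frequencies $\lesssim\Lambda'$. For $\alpha\ne0$, the iterated commutator $G^{(\alpha)}$ of the derivatives $\partial^\alpha$ with $G$ satisfies
\[
 \|G^{(\alpha)}\|_{\dot H^{1/2}\to\dot H^{-1/2}}\lesssim_\alpha(\Lambda')^{|\alpha|-\frac12}.
\]
In particular, $G$ and $\cD$ preserve $\Lambda'$-regularity.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the energy estimate and the local Schauder estimates for equations in divergence form~\cite[Section 8.11]{GT}. Below the level $\min\eta$, the gradient of a bounded periodic harmonic function decays like $e^y$.

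The function $p_0$ is positive and harmonic, and it vanishes on the surface. Hopf's lemma holds in $C^{1,\gamma}$ domains~\cite{Wi}, so $-\partial_yp_0>0$ on the surface. The lower bound is uniform, because the surfaces under consideration form a compact subset of $C^{5/4}$. It extends to $\Omega$ by the maximum principle. Thus $p_0\sim|z|$, and Green's identity gives
\[
 2\int_\Omega p_0|\nabla\tilde f|^2=\int_\Omega p_0\Delta(\tilde f^2)\le\int_{\partial\Omega}|\nabla p_0|f^2 .
\]

In a $C^{1,\gamma}$ domain, the Poisson kernel is at most a constant times the distance to the boundary, divided by the cube of the distance to the pole~\cite{Wi,GW}. Hence $|f^*(\cdot,z)|\lesssim k_{|z|}*|f|$. For $|z|\ge\mu^{-1}$, part (iii) follows from the interior gradient estimate and the decay in depth. For $|z|\le\mu^{-1}$, we use the boundary Schauder estimate on a ball of radius comparable to $\mu^{-1}$, together with $\mu^{-j}|\nabla^jf|\lesssim k_{1/\mu}*|f|$ for $j\le2$.

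Finally, by \eqref{weak} and the Lax--Milgram lemma, $G\colon\dot H^{1/2}\to\dot H^{-1/2}$ is a smooth function of the uniformly elliptic matrix $A\in L^\infty$, with bounded derivatives. The operator $G^{(\alpha)}$ is the derivative $\partial_b^\alpha G(\eta(\cdot+b))$ at $b=0$. Since $\|\partial^\alpha A\|_{L^\infty}\lesssim(\Lambda')^{|\alpha|-1/2}$ for $\alpha\ne0$, the chain rule gives (iv).
\end{proof}

For regular $f$, part (iii) implies
\begin{equation}\label{Gbound}
 \|Gf\|_{L^\infty}+\|\cD f\|_{L^\infty}\la N^{\frac12}\|f\|_{C^{1/2}}\la N\|f\|_{L^\infty}.
\end{equation}
Freezing the slope gains half a derivative.

\begin{lemma}\label{lem:freeze}
Let $\|\eta\|_{C^{3/2+\ve}}\le2K$, let $\eta$ have frequencies $\lesssim N_+$, and put $q_0=\nabla\eta(x_0)$. For regular $f$ and dyadic $\mu\le N^2$,
\begin{align}
 |P_\mu(G-G_{q_0})f(x)|&\la\mu^{\frac12}\langle\mu(x-x_0)\rangle^{\frac12}\|f\|_{L^\infty},\label{fr1}\\
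 |(G-G_{q_0})f(x)|+|(\cD-\cD_{q_0})f(x)|&\la N^{\frac12}\langle N(x-x_0)\rangle^{\frac12}\|f\|_{L^\infty},\label{fr2}\\
 |G_{q_0}f(x_0)|+|\nabla f(x_0)|&\la N\,\|\langle N(\cdot-x_0)\rangle^{-\frac12}f\|_{L^\infty}.\label{fr3}
\end{align}
\end{lemma}

\begin{proof}
Let $\phi$ be the kernel of $P_\mu$ centered at $x$, and let $\Phi=e^{z\cD_{q_0}}\phi$. Then $|\nabla\Phi(x',z)|\lesssim\mu^3\langle\mu(x'-x)\rangle^{-10}$. Applying \eqref{weak} to $Gf$ and to $G_{q_0}\phi$, we get
\[
 P_\mu(G-G_{q_0})f(x)=\iint(A-A(q_0))\nabla f^*\cdot\nabla\Phi .
\]
Here $|A(x')-A(q_0)|\lesssim|x'-x_0|^{1/2}$, and $\int\|\nabla f^*(\cdot,z)\|_{L^\infty}dz\la\|f\|_{L^\infty}$ by Lemma~\ref{lem:ell}(iii). This proves \eqref{fr1}. The function $(G-G_{q_0})f$ is regular and has mean zero, so summing over $\mu\le N^{1+2\ve}$ gives \eqref{fr2}. For \eqref{fr3}, the kernels of $G_{q_0}P_\mu$ and $\nabla P_\mu$ have integral $O(\mu\langle N/\mu\rangle^{1/2})$ against the weight $\langle Nx\rangle^{1/2}$, and we sum over the same range.
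\end{proof}

\subsection{Variation formulas}
Write \eqref{ww} as $\partial_tU=F(U)$ with $U=(\eta,\psi)$. We use $v$ both for the velocity field and for its trace $(V,B)$, and we recall that $B=\cD\psi$ and $V=\nabla\psi-B\nabla\eta$. The second component of any pair is taken modulo functions of time, and its norms are quotient norms.

For a variation $\Xi=(h,\phi)$ of $U$, Alinhac's good unknown~\cite{Al,La} is
\[
 \Xi^\flat=(h,u)=(h,\phi-Bh).
\]
The inverse map is $(h,u)^\sharp=(h,u+Bh)$. Let $d_\Xi$ denote the derivative in the direction $\Xi$. The variation of $\tilde f$ is the harmonic extension of $d_\Xi f-h\cD f$. This gives the usual shape derivative formulas
\begin{equation}\label{shape}
\begin{aligned}
 d_\Xi(\cD f)&=\cD(d_\Xi f-h\cD f)+h\cD^2f,\\
 d_\Xi(Gf)&=G(d_\Xi f-h\cD f)-\dv\bigl(h(\nabla f-\cD f\,\nabla\eta)\bigr).
\end{aligned}
\end{equation}
Taking $\Xi=(1,0)$ and $f=\psi$ shows that $GB=-\dv V$.

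Let dots denote derivatives along the line $U+\theta\Xi$. All objects below, including $u$, are evaluated at $U+\theta\Xi$. With $b=\cD u$, we obtain from \eqref{shape}
\begin{gather}
 \dot B=b+h\cD B,\qquad\dot V=\nabla u+h\nabla B-\dot B\nabla\eta,\label{vdot}\\
 \dot F_1=Gu-\dv(Vh),\qquad\dot F_2-B\dot F_1=-h-V\cdot(\nabla u+h\nabla B).\label{Fdot}
\end{gather}
We differentiate again, using $\dot u=-\dot Bh$ and $\nabla u+h\nabla B=\nabla\phi-B\nabla h$:
\begin{equation}\label{Fddot}
\begin{aligned}
 \ddot F_1&=-G\bigl(h(b+\dot B)\bigr)-\dv\bigl(h(\nabla u-b\nabla\eta+\dot V)\bigr),\\
 \ddot F_2-B\ddot F_1&=\dot B(Gu-h\dv V)-\dot V\cdot(\nabla u+h\nabla B).
\end{aligned}
\end{equation}

The pressure and the Taylor coefficient of a state $U$ are
\[
 p=\bigl(\eta+\tfrac12|v|^2\bigr)^{\sim}-\tfrac12|v|^2-y,\qquad
 a=-\partial_yp|_{y=\eta}=1+v\cdot\cD v-\cD\bigl(\eta+\tfrac12|v|^2\bigr).
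\]
Since $F^\flat=(G\psi,-\eta-\frac12|v|^2)$, the derivation $d_F+v\cdot\nabla$ satisfies Euler's equation in $\Omega$:
\begin{equation}\label{euler}
 (d_F+v\cdot\nabla)v=-\nabla(p+y).
\end{equation}

Now let $U(t)$ be any smooth curve of states. We call $E=\partial_tU-F(U)$ its \emph{residual} and write $D_t=\partial_t+V\cdot\nabla$. Then \eqref{euler} gives
\begin{equation}\label{DtB}
 D_tB=a-1+d_EB .
\end{equation}
Define the linearized operator
\[
 \cL(h,u)=\bigl(\partial_th+\dv(Vh)-Gu,\ D_tu+ah\bigr).
\]
By \eqref{Fdot} and \eqref{DtB},
\begin{equation}\label{linid}
 (\partial_t\Xi-d_\Xi F)^\flat=\cL\,\Xi^\flat+(0,h\,d_EB).
\end{equation}

\section{Functional framework}\label{sec:frame}

We measure errors in the norm $X$ and increments in the norm $Y$, where
\[
 \|(h,u)\|_X=\|h\|_{L^\infty}+\|u\|_{C^{1/2}},\qquad
 \|(h,u)\|_Y=\|h\|_{L^\infty}+N^{\frac12}\|u\|_{L^\infty}.
\]
For regular pairs we have $\|\cdot\|_X\la\|\cdot\|_Y$. A smooth curve $U$ on $[0,T]$ is \emph{admissible at frequency $N$} if it has frequencies $\le2N$ and
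\begin{gather}
 \sup_t\bigl(\|\eta\|_{C^{3/2+\ve}}+\|(V,B)\|_{C^{1+\ve}}\bigr)\le K,\label{adm1}\\
 \|E^\flat\|_{L^1_tX}\le N^{-2},\qquad\|E^\flat\|_{L^\infty_tX}\le N .\label{adm2}
\end{gather}
In this case $U$, $V$, $B$, $a$, their first time derivatives, and $E$ are $N$-regular. We put
\[
 \rho(t)=1+N^2\|E^\flat(t)\|_X,\qquad\text{so that}\qquad\int_0^T\rho\,dt\le2 .
\]
Throughout Sections~\ref{sec:frame}--\ref{sec:as}, $U$ is admissible. The following bound is the main result of this section.

\begin{proposition}[Pointwise linear estimate]\label{prop:lin}
Let $\cL W=f$, where $W(0)$ and $f$ are $\Lambda$-regular. Then
\[
 \|W\|_{L^\infty_tY}\la N^{\frac12}\bigl(\|W(0)\|_X+\|f\|_{L^1_tX}\bigr).
\]
\end{proposition}

Its proof uses two lemmas. They adapt to approximate solutions the pressure and energy estimates that are known for exact ones, compare~\cite{La,IPTT}.

\begin{lemma}\label{lem:coef}
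We have $a\gtrsim1$, $\|a\|_{C^{1/2+\ve}}\lesssim1$, and
\[
 \|D_ta\|_{L^\infty}+\|D_t\nabla\eta\|_{L^\infty}+\|\nabla E_1\|_{L^\infty}+\|d_EB\|_{C^{1+\ve}}\lesssim\rho .
\]
\end{lemma}

\begin{proof}
The field $v$ is harmonic, so $\|e^{-y/2}\nabla v\|_{C^\ve(\Omega)}\lesssim1$. Since $\Delta(p-p_0)=-|\nabla v|^2$, we have $p\ge p_0$. The first two claims follow from Lemma~\ref{lem:ell}(i),(ii).

Let $\pi=(d_F+v\cdot\nabla)p$. It is bounded and vanishes on the surface. From \eqref{euler} and $\Delta v=0$ we compute
\[
 \Delta\pi=4\,\partial_i(\partial_iv_j\,\partial_jp)+2\operatorname{tr}(\nabla v)^3 .
\]
Hence $\nabla\pi$ is bounded by Lemma~\ref{lem:ell}(i). So is
\[
 d_Fa+V\cdot\nabla a=(-\partial_y\pi+\partial_yv\cdot\nabla p)|_{y=\eta}.
\]
It remains to estimate the contribution of the residual. By \eqref{vdot} and \eqref{Gbound}, $\|d_E(V,B)\|_{L^\infty}\la N^{1/2}\|E^\flat\|_X$. By \eqref{shape} and the formula for $a$, it follows that
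\[
 \|d_Ea\|_{L^\infty}+\|d_EB\|_{C^{1+\ve}}+\|\nabla E_1\|_{L^\infty}\la N^{\frac32}\|E^\flat\|_X .
\]
The left side is therefore $O(\rho)$. The bound on $D_t\nabla\eta$ follows by differentiating $D_t\eta=B+E_1$.
\end{proof}

For $W=(h,u)$ define the energy
\[
 \cE(W)=\int ah^2+uGu\,dx\sim\|h\|_{L^2}^2+\|u\|_{\dot H^{1/2}}^2 .
\]

\begin{lemma}\label{lem:energy}
If $\cL W=f$, then
\begin{equation}\label{energy}
 \tfrac12\tfrac d{dt}\cE(W)=\langle f_1,ah\rangle+\langle f_2,Gu\rangle+O(\rho\,\cE(W)).
\end{equation}
For $\Lambda$-regular $W(0)$ and $f$ there is a unique solution, and $W$ and $\partial_tW$ are $\Lambda$-regular.
\end{lemma}

\begin{proof}
The error term in \eqref{energy} equals
\[
 \tfrac12\int(D_ta-a\dv V)h^2+\tfrac12\langle(d_EG)u,u\rangle+\Bigl[\tfrac12\langle(d_FG)u,u\rangle-\langle Gu,V\cdot\nabla u\rangle\Bigr].
\]
By \eqref{weak}, the second term is $O(\|\nabla E_1\|_{L^\infty}\cE)$. Thus Lemma~\ref{lem:coef} handles the first two terms. Let $\mathbf n=(-\nabla\eta,1)$. By \eqref{shape} and the divergence theorem, the bracket equals
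\[
 \int_{\bT^2}\tfrac12(v\cdot\mathbf n)|\nabla\tilde u|^2-(v\cdot\nabla\tilde u)(\mathbf n\cdot\nabla\tilde u)\,dx
 =-\int_\Omega\partial_iv_j\,\partial_i\tilde u\,\partial_j\tilde u=O(\cE).
\]

The coefficients are smooth, so $G$ is an elliptic pseudodifferential operator of order one. In the unknowns $(\sqrt a\,h,(1+G)^{1/2}u)$, the equation is a first order system whose generator is skew-adjoint modulo order zero. It therefore has a unique smooth solution.

For the quantitative bound, put $W_\alpha=\Lambda^{-|\alpha|}\partial^\alpha W$ and $S_j=\sum_{|\alpha|\le j}\cE(W_\alpha)^{1/2}$. For $|\alpha|\le j$, the difference $\cL W_\alpha-\Lambda^{-|\alpha|}\partial^\alpha f$ is a linear combination of the pairs
\[
 \Lambda^{-|\gamma|}\bigl(\dv(\partial^\gamma V\,h_{\alpha'})-G^{(\gamma)}u_{\alpha'},\ \partial^\gamma V\cdot\nabla u_{\alpha'}+\partial^\gamma a\,h_{\alpha'}\bigr),\qquad\gamma\ne0,\quad|\alpha'|\le j-1 .
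\]
Since $V$ and $a$ are $N$-regular, their H\"older bounds give $\|\partial^\gamma V\|_{L^\infty}\lesssim\Lambda^{|\gamma|-1}$ and $\|\partial^\gamma a\|_{L^\infty}\lesssim\Lambda^{|\gamma|-1/2}$. Also,
\[
 \|h_{\alpha'}\|_{H^s}+\|u_{\alpha'}\|_{\dot H^{s+1/2}}\lesssim\Lambda^sS_j\qquad(0\le s\le1).
\]
Lemma~\ref{lem:ell}(iv) gives $\|G^{(\gamma)}u_{\alpha'}\|_{\dot H^{\pm1/2}}\lesssim\Lambda^{|\gamma|\pm1/2}S_j$. By interpolation, each pair above is $O(S_j)$ in $L^2\times\dot H^{1/2}$. Now \eqref{energy} and Gronwall's inequality give $S_j\lesssim_j\Lambda^C$, with $C$ independent of $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lin}]
\emph{Step 1: Local norms.} For dyadic $M\ge1$ put $\ell_M=M^{-1/2+\ve}$ and
\[
 \|g\|_{(M)}=\sup_{x_0}\,\ell_M^{-1}\|g\|_{L^2(B(x_0,\ell_M))}.
\]
This norm is translation invariant, so convolution with an integrable kernel is bounded on it. Moreover,
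\begin{equation}\label{loc}
 \|g\|_{(M)}\lesssim\|g\|_{L^\infty},\qquad
 \|g\|_{(M)}\lesssim\max(1,M/\mu)^{\frac12}\|g\|_{(\mu)},\qquad
 \|g_M\|_{L^\infty}\lesssim M^{\frac12+\ve}\|g_M\|_{(M)}.
\end{equation}
Let $W=(h,u)$, and set
\[
 \fm(t)=\Bigl|\int h\,dx\Bigr|+\sup_MM^{\frac\ve2}\bigl(\|h_M\|_{(M)}+M^{\frac12}\|u_M\|_{(M)}\bigr),\qquad
 \|f\|_*=\|f_1\|_{C^\ve}+\|f_2\|_{C^{1/2+\ve}}.
\]
We will prove that
\begin{equation}\label{mgoal}
 \sup_t\fm(t)\lesssim\|W(0)\|_*+\int_0^T\|f\|_*\,dt .
\end{equation}
Since $W$ is regular, the proposition follows from \eqref{mgoal} by summing the last bound in \eqref{loc} over $M\le N_+$.

Fix $M$. Write $P_<=P_{\le M/32}$ and $g_<=P_<g$, and abbreviate $\|\cdot\|_{(M)}$ by $\|\cdot\|$. From \eqref{loc},
\begin{equation}\label{hilo}
\begin{gathered}
 \|h-h_<\|+M^{\frac12}\|u-u_<\|\lesssim M^{-\frac\ve2}\fm,\\
 \|h_<\|+M^{-\frac12}\|\nabla h_<\|+\|\nabla u_<\|\lesssim M^{\frac12}\fm .
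\end{gathered}
\end{equation}
Let $x(t)$ be a trajectory of $V$. Choose a Schwartz function $\chi_0\ge0$ with Fourier support in $|\xi|\le\frac1{100}$ and with $\chi_0\ge1$ on the unit disc. Let $\chi$ be the periodization of $\ell_M^{-1}\chi_0((x-x(t))/\ell_M)$. Since $V$ is Lipschitz,
\begin{equation}\label{chi}
 \|\chi g\|_{L^2}+\|(D_t\chi)g\|_{L^2}+\ell_M\|(\nabla\chi)g\|_{L^2}\lesssim\|g\| .
\end{equation}
We apply \eqref{energy} to the pair
\[
 Z=\chi\,(h_M,\ u_M+h_<B_M),
\]
which has frequencies $\sim M$. The term $h_<B_M$ cancels the leading interaction of the low frequencies of $h$ with the high frequencies of the background. We claim that
\begin{equation}\label{claim}
 |\langle(\cL Z)_1,aZ_1\rangle|+|\langle(\cL Z)_2,GZ_2\rangle|\lesssim M^{-\frac\ve2}(\rho\fm+\|f\|_*)\,\cE(Z)^{\frac12}.
\end{equation}

\emph{Step 2: The first component.} Using $GB=-\dv V$, we find
\begin{align*}
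 (\cL Z)_1={}&(D_t\chi)h_M+\chi\Bigl(P_Mf_1+\dv[V,P_M](h-h_<)-[P_M\dv,h_<](V-V_<)\Bigr)\\
 &-[G,\chi P_M]u-[G,\chi h_<P_M]B .
\end{align*}
The operator $\dv[V,P_M]$ has kernel $O(k_{1/M})$, and
\[
 \|[P_M\dv,h_<](V-V_<)\|\lesssim M^{-1-\ve}\|\nabla h_<\| .
\]
By \eqref{hilo} and \eqref{chi}, the first line is $O(M^{-\ve/2}(\fm+\|f\|_*))$ in $L^2$.

For the second line, let $\vartheta(x)$ have frequencies $\le M/8$, and let $\phi=aZ_1$. We use $\vartheta P_Mg^*$ and $P_M(\vartheta\phi^*)$ as extensions in \eqref{weak}. This gives
\[
 \langle[G,\vartheta P_M]g,\phi\rangle=\iint\bigl(\vartheta[A,P_M]\nabla g^*+P_Mg^*\,A\nabla\vartheta\bigr)\cdot\nabla\phi^*-\iint P_M(A\nabla g^*)\cdot\nabla\vartheta\ \phi^* .
\]
Only the frequencies $\sim M$ of $\phi^*$ contribute to the last integral. By Lemma~\ref{lem:ell}(ii) and the bound on $a$ in $C^{1/2+\ve}$,
\[
 \iint\langle Mz\rangle|\nabla\phi^*|^2\lesssim\|\phi\|_{\dot H^{1/2}}^2+M\|\phi\|_{L^2}^2\lesssim M\cE(Z).
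\]
Therefore
\begin{equation}\label{Gcomm}
 |\langle[G,\vartheta P_M]g,\phi\rangle|\lesssim\Bigl(\int_{-\infty}^0\frac{M\kappa(z)^2}{\langle Mz\rangle}\,dz\Bigr)^{\frac12}\cE(Z)^{\frac12},
\end{equation}
where
\[
 \kappa(z)=\|\vartheta[A,P_M]\nabla g^*\|_{L^2_x}+\|\nabla\vartheta\,P_Mg^*\|_{L^2_x}+M^{-1}\|\nabla\vartheta\cdot P_M(A\nabla g^*)\|_{L^2_x}.
\]
Note that $[A,P_M]$ has kernel $O(M^{-1/2-\ve}k_{1/M})$.

For $\vartheta=\chi$ and $g=u$, Lemma~\ref{lem:ell}(iii) gives
\[
 \kappa(z)\lesssim M^{-\frac12-\ve}\|\nabla u^*(\cdot,z)\|\lesssim M^{-\frac12-\ve}\sum_\mu\frac{\|u_\mu\|}{\mu^{-1}+|z|}.
\]
By \eqref{loc}, the first factor on the right of \eqref{Gcomm} is at most a constant times
\[
 M^{-\ve}\Bigl(\sum_{\mu\le M}\frac{\mu\sqrt{\log2M}}{M^{1/2}}\|u_\mu\|+\sum_{\mu>M}\mu^{\frac12}\|u_\mu\|\Bigr)\lesssim M^{-\ve}\sqrt{\log2M}\ \fm .
\]
For $\vartheta=\chi h_<$ and $g=B$, we use $\|\nabla B^*(\cdot,z)\|_{C^\ve}\lesssim e^{z/2}$ and \eqref{hilo} to get
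\[
 \kappa(z)\lesssim e^{z/2}\bigl(M^{-\frac12-\ve}\|\vartheta\|_{L^2}+M^{-1-\ve}\|\nabla\vartheta\|_{L^2}\bigr)\lesssim e^{z/2}M^{-\ve}\fm .
\]
This leads to the same bound. We have proved \eqref{claim} for the first component.

\emph{Step 3: The second component.} By Lemma~\ref{lem:ell}(iii), $\|GZ_2\|_{L^2}\lesssim M^{1/2}\cE(Z)^{1/2}$. It is thus enough to bound $(\cL Z)_2$ in $L^2$ by $M^{-(1+\ve)/2}(\rho\fm+\|f\|_*)$. By \eqref{DtB},
\begin{align*}
 (\cL Z)_2={}&(D_t\chi)(u_M+h_<B_M)+\chi\Bigl(P_Mf_2+[V,P_M]\cdot\nabla u+[a,P_M](h-h_<)\\
 &-[P_M,h_<](a-a_<)+h_<\bigl([V,P_M]\cdot\nabla B+P_Md_EB\bigr)+B_MD_th_<\Bigr).
\end{align*}
We have
\[
 \|[V,P_M]\cdot\nabla g\|\lesssim\|g-g_<\|+M^{-1-\ve}\|\nabla g_<\|,
\]
and the same bound holds in $L^\infty$. In particular, $B_M$ and $[V,P_M]\cdot\nabla B+P_Md_EB$ are $O(M^{-1-\ve})$ and $O(\rho M^{-1-\ve})$, respectively. The two commutators that involve $a$ are bounded by $M^{-1/2-\ve}(\|h-h_<\|+M^{-1}\|\nabla h_<\|)$. So \eqref{hilo} takes care of all terms except the last. For that term we write
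\[
 D_th_<=P_<f_1+P_<Gu+\bigl(V\cdot\nabla h_<-P_<\dv(Vh)\bigr).
\]
The bracket is $O(\|h\|)=O(M^{1/2}\fm)$. For $\mu\le M$ we use $\|Gu_\mu\|\lesssim\mu\|u_\mu\|$. For $\mu>M$ we use the identity
\[
 Gg=-\dv\int_{-\infty}^{\eta}\nabla_x\tilde g\,dy
\]
and Lemma~\ref{lem:ell}(iii), which give $\|P_<Gu_\mu\|\lesssim M\log(2\mu)\|u_\mu\|$. Summing, we find $\|D_th_<\|\lesssim M^{1/2}\fm+\|f\|_*$. This completes the proof of \eqref{claim}.

\emph{Step 4: Conclusion.} From \eqref{energy} and \eqref{claim},
\[
 M^{\frac\ve2}\cE(Z(t))^{\frac12}\lesssim\fm(0)+\int_0^t(\rho\fm+\|f\|_*)\,dt' .
\]
The mean of $h$ obeys the same bound, because $\partial_t\int h=\int f_1$. Every point lies on a trajectory, so the component $Z_1$ gives this bound for $M^{\ve/2}\|h_M\|_{(M)}$, for all $M$. These bounds control $h_<B_M$, and then $Z_2$ gives the bound for $M^{(1+\ve)/2}\|u_M\|_{(M)}$. Gronwall's inequality yields \eqref{mgoal}.
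\end{proof}

\section{Bilinear estimates}\label{sec:bil}

According to \eqref{Fddot}, the leading quadratic term produced by an increment $W=(h,u)$ is
\[
 \cR(W)=\Bigl(-G(hb)-\dv\bigl(h(\nabla u-b\nabla\eta)\bigr),\ \tfrac12(1+|\nabla\eta|^2)b^2-\tfrac12|\nabla u|^2\Bigr),\qquad b=\cD u .
\]
It satisfies $\|\cR(W)\|_Y\la N^{3/2}\|W\|_Y^2$. The next proposition removes it, up to an error that is half a derivative better.

\begin{proposition}[Normal form]\label{prop:nf}
Let $W$ and $\cL W$ be $\Lambda$-regular, with $\|W\|_{L^\infty_tY}\le\fe$. Then there is a pair $Q$ such that $Q$ and $\partial_tQ$ are $\Lambda$-regular and, at each time,
\[
 \|Q\|_Y\la N\fe^2,\qquad\|\cL Q-\cR(W)\|_X\la N\fe\bigl(\rho\fe+\|\cL W\|_X\bigr).
\]
\end{proposition}

We first solve the problem with constant coefficients. By Lemma~\ref{lem:coef}, the parameter $\nu=(q,a)$ ranges over a fixed compact convex subset of $\bR^2\times(0,\infty)$. Put $\cA_\nu(h,u)=(-G_qu,ah)$ and
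\[
 \mathsf b(\xi,\zeta)=\xi\cdot\zeta-(1+|q|^2)\overline{\beta(\xi)}\beta(\zeta).
\]
If we replace $G,\cD,\nabla\eta$ by $G_q,\cD_q,q$ in $\cR(W)$, we obtain $\cR_\nu(W,W)$. Here $\cR_\nu$ is the bilinear multiplier that maps the modes $(h,u)e^{i\xi\cdot x}$ and $(h',u')e^{i\zeta\cdot x}$ to
\begin{equation}\label{Rsym}
 \bigl(\mathsf b(\xi+\zeta,\zeta)\,hu',\ -\tfrac12\mathsf b(-\xi,\zeta)\,uu'\bigr)e^{i(\xi+\zeta)\cdot x}.
\end{equation}
The function $\mathsf b$ is positively homogeneous of degree one in each variable, and $\mathsf b(\zeta,\zeta)=0$. In particular, \eqref{Rsym} vanishes if one of $\xi,\zeta,\xi+\zeta$ is zero.

For a dyadic triple $\vec\mu=(\mu_0,\mu_1,\mu_2)$, let $\mu_-$ and $\mu_+$ be its smallest and largest entries. Only triples whose two largest entries are comparable contribute. We measure a pair at frequency $\mu$ by
\[
 |(h,u)|_\mu=|h|+\mu^{\frac12}|u| .
\]

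\begin{lemma}\label{lem:hom}
For each $\vec\mu$ there is a bilinear operator
\[
 \cB_\nu(w,w')(x)=\int_{\bR^4}\cK_\nu(y_1,y_2)\bigl[w(x-y_1),w'(x-y_2)\bigr]\,dy_1\,dy_2,
\]
with output frequencies $\sim\mu_0$, such that for $w=W_{\mu_1}$ and $w'=W_{\mu_2}$,
\begin{equation}\label{hom}
 \cA_\nu\cB_\nu(w,w')-\cB_\nu(\cA_\nu w,w')-\cB_\nu(w,\cA_\nu w')=P_{\mu_0}\cR_\nu(w,w').
\end{equation}
Use the norms $|\cdot|_{\mu_1}$, $|\cdot|_{\mu_2}$ for the inputs and $|\cdot|_{\mu_0}$ for the output. Then $\cK_\nu$ and each of its derivatives in $\nu$ is $(\mu_0\mu_+)^{1/2}$ times an $L^1$-normalized Schwartz function adapted to the region
\begin{equation}\label{region}
\begin{aligned}
 &|y_1|\lesssim\mu_1^{-1},\quad|y_2|\lesssim\mu_2^{-1}&&\text{if }\mu_0\sim\mu_+,\\
 &|y_1|\lesssim\mu_0^{-1},\quad|y_1-y_2|\lesssim\mu_+^{-1}&&\text{if }\mu_0\ll\mu_+ .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
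As coordinates we take the smallest of the frequencies $\xi,\zeta,\xi+\zeta$ and one of the other two. Say that a symbol has \emph{size} $s$ if it is $O(s)$, each derivative in the first coordinate costs $\mu_-^{-1}$, each derivative in the second costs $\mu_+^{-1}$, and derivatives in $\nu$ cost nothing.

Both symbols in \eqref{Rsym} have size $\mu_-\mu_+$. This follows from homogeneity if the smallest frequency is an argument of $\mathsf b$. If it is the difference of the arguments, it follows from $\mathsf b(\zeta,\zeta)=0$. With respect to the weighted norms, the two sizes become $\mu_-\mu_+\mu_2^{-1/2}$ and $\mu_-\mu_+(\mu_0/\mu_1\mu_2)^{1/2}$. The product of any two entries of $\vec\mu$ is $\gtrsim\mu_-\mu_+$, so both are $\lesssim(\mu_-\mu_0\mu_+)^{1/2}$.

The symbol of $\cA_\nu$ has eigenvalues $\pm i\sqrt{a\lambda}$, and its spectral projections have size one in the weighted norms. To solve \eqref{hom} we have to divide by the functions
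\[
 \sqrt a\,\bigl(\pm\sqrt{\lambda(\xi+\zeta)}\pm\sqrt{\lambda(\xi)}\pm\sqrt{\lambda(\zeta)}\bigr).
\]
Since $\lambda$ is a norm, its three values $l_1\le l_2\le l_3$ satisfy $l_3\le l_1+l_2$. Thus
\[
 \sqrt{l_1}+\sqrt{l_2}-\sqrt{l_3}\ge\tfrac12\sqrt{l_1},
\]
and every divisor has modulus $\gtrsim\mu_-^{1/2}$. Suppose that $\mu_-\ll\mu_+$. If the two large terms have the same sign, then the divisor has modulus and size comparable to $\mu_+^{1/2}$. Otherwise their sum has size $\mu_-\mu_+^{-1/2}$. In every case the reciprocal of the divisor has size $\mu_-^{-1/2}$.

The quotient therefore has size $(\mu_0\mu_+)^{1/2}$. We multiply it by the symbol of $P_{\mu_0}$ and by enlarged cutoffs to $|\xi|\sim\mu_1$ and $|\zeta|\sim\mu_2$, and take the inverse Fourier transform.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nf}]
Let $\nu(x)=(\nabla\eta,a)(t,x)$. By Lemma~\ref{lem:coef},
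\begin{equation}\label{nu}
 |\nu(x)-\nu(x')|\lesssim|x-x'|^{\frac12},\qquad|D_t\nu|\lesssim\rho .
\end{equation}
We define
\[
 Q=\sum_{\vec\mu\,:\,\mu_1,\mu_2\le N_+}Q^{\vec\mu},\qquad Q^{\vec\mu}(x)=\cB_{\nu(x)}(W_{\mu_1},W_{\mu_2})(x).
\]
The sum has $O(\log^3N)$ terms. Derivatives fall on $W$ or on $\nu$, so $Q$ and $\partial_tQ$ are $\Lambda$-regular. Since $|W_\mu|_\mu\la\fe$, we have $|Q^{\vec\mu}|_{\mu_0}\la(\mu_0\mu_+)^{1/2}\fe^2$. Hence $\|Q\|_Y\la N\fe^2$.

\emph{Step 1: Freezing the quadratic term.} Fix $x_0$, and let $b_0=\cD_{q_0}u$ with $q_0=\nabla\eta(x_0)$. We have $|b|+|b_0|+|\nabla u|\la N^{1/2}\fe$. By \eqref{fr2},
\[
 |b-b_0|+|b\nabla\eta-b_0q_0|\la\fe\langle N(x-x_0)\rangle^{\frac12}.
\]
Apply \eqref{fr2} to $hb$, and apply \eqref{fr3} to $h(b-b_0)$ and $h(b\nabla\eta-b_0q_0)$. The two components of $\cR(W)-\cR_{\nu(x_0)}(W,W)$ at the point $x_0$ are then $\la N\fe^2$ and $\la N^{1/2}\fe^2$. So, up to an error $\la N\fe^2$ in $Y$, we may replace $\cR(W)(x)$ by
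\[
 \sum_{\vec\mu}\bigl(P_{\mu_0}\cR_\nu(W_{\mu_1},W_{\mu_2})\bigr)(x)\Big|_{\nu=\nu(x)} .
\]
All errors in this proof are regular, so a bound in $Y$ implies a bound in $X$. From now on we fix $\vec\mu$ and write $w=W_{\mu_1}$, $w'=W_{\mu_2}$.

\emph{Step 2: Applying $\cL$.} We claim that
\begin{equation}\label{LQ}
 \cL Q^{\vec\mu}(x)=\bigl(\cB_\nu(D_tw,w')+\cB_\nu(w,D_tw')+\cA_\nu\cB_\nu(w,w')\bigr)(x)\Big|_{\nu=\nu(x)}
\end{equation}
up to an error $\la N\rho\fe^2$ in $Y$. There are four contributions to this error.

The first is $(\dv V\,Q_1^{\vec\mu},0)$, and the second arises when $D_t$ falls on $\nu$. Both are acceptable by \eqref{nu} and the bound for $Q^{\vec\mu}$.

The third arises from commuting $D_t$ with the translations in $\cB_\nu$. After an integration by parts, it is a bilinear expression in $w,w'$ with kernel
\[
 \sum_{j=1,2}\dv_{y_j}\bigl((V(x)-V(x-y_j))\,\cK_\nu(y_1,y_2)\bigr).
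\]
Since $V$ is Lipschitz, this kernel obeys the same $L^1$ bound as $\cK_\nu$. This is clear in the first case of \eqref{region}. In the second case, the first order part of the operator acting on $\cK_\nu$ is
\[
 (V(x)-V(x-y_1))\cdot(\nabla_{y_1}+\nabla_{y_2})+(V(x-y_1)-V(x-y_2))\cdot\nabla_{y_2},
\]
which costs $\mu_0|y_1|+\mu_+|y_1-y_2|$.

The fourth lies in the first component. At a point $x_0$ it is, up to sign,
\[
 (G-G_{q_0})Q_2^{\vec\mu}(x_0)+G_{q_0}\bigl(Q^{\vec\mu}-\cB_{\nu(x_0)}(w,w')\bigr)_2(x_0).
\]
We have $|Q_2^{\vec\mu}|\la N^{1/2}\fe^2$. By \eqref{nu}, the function to which $G_{q_0}$ is applied in the last term is $\la|x-x_0|^{1/2}N^{1/2}\fe^2$. So \eqref{fr2} and \eqref{fr3} bound both terms by $N\fe^2$. This proves \eqref{LQ}.

\emph{Step 3: Using the equation for $W$.} For a base point $x'$, set
\[
 Z_\mu^{x'}=D_tW_\mu+\cA_{\nu(x')}W_\mu .
\]
Then $Z_\mu^{x'}-P_\mu\cL W$ equals
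\[
 [V\cdot\nabla,P_\mu]W+\Bigl(P_\mu(G-G_{q(x')})u-P_\mu(h\dv V),\ -P_\mu\bigl((a-a(x'))h\bigr)\Bigr).
\]
The commutator is bounded on $L^\infty$. By \eqref{fr1} and \eqref{nu},
\begin{equation}\label{Zb}
 |Z_\mu^{x'}(x)|_\mu\la\langle\mu(x-x')\rangle^{\frac12}\bigl(\fe+\|\cL W\|_X\bigr).
\end{equation}
By \eqref{hom}, the right side of \eqref{LQ} differs from the corresponding term in Step 1 by $S(x,x)$, where
\[
 S(x,x')=\cB_{\nu(x')}(Z_{\mu_1}^{x'},w')(x)+\cB_{\nu(x')}(w,Z_{\mu_2}^{x'})(x).
\]
Put $\Theta=\mu_+\fe(\fe+\|\cL W\|_X)$. In both regions of \eqref{region} we have $\mu_j|y_j|\lesssim\mu_+/\mu_0$. So \eqref{Zb} gives
\begin{equation}\label{S1}
 |S(x,x')|_{\mu_0}\la\Theta\,\langle\mu_0(x-x')\rangle^{\frac12}.
\end{equation}
This bounds $S(x,x)$ in $L^\infty$.

It remains to bound the second component of $S(x,x)$ in $C^{1/2}$. The function $S(\cdot,x')$ has frequencies $\lesssim\mu_0$, so \eqref{S1} implies
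\[
 |S(x,x')-S(x',x')|_{\mu_0}\la\Theta\,(\mu_0|x-x'|)^{\frac12}.
\]
Next, $S$ depends on $x'$ only through $\nu(x')$. By \eqref{Zb}, we have $|D_tW_\mu+\cA_\nu W_\mu|_\mu\la\mu^{1/2}(\fe+\|\cL W\|_X)$ for every $\nu$. The derivative of $S$ with respect to $\nu$ is therefore $\la\mu_0^{1/2}\Theta$, and \eqref{nu} yields
\[
 |S(x,x)-S(x,x')|_{\mu_0}\la\Theta\,(\mu_0|x-x'|)^{\frac12}.
\]
The second component carries the weight $\mu_0^{1/2}$ in $|\cdot|_{\mu_0}$. The last two estimates thus show that $x\mapsto S(x,x)$ has $X$ norm $\la\Theta$. Summing over $\vec\mu$ completes the proof.
\end{proof}

\section{Almost sure bounds for the linearized evolution}\label{sec:as}

A block of Gaussian modes does not suffer the loss in Proposition~\ref{prop:lin}. This is the only place where the evolution of the random data is estimated. We write $N_-=N^{1/(1+\ve)}$.

\begin{proposition}\label{prop:gauss}
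Let $U$ be a deterministic admissible curve. For $N_-\le R\le N$ let $L^R$ solve
\[
 \cL L^R=0,\qquad L^R(0)=(\eta^\omega_{\le R}-\eta^\omega_{\le N_-},0).
\]
Outside an event of probability $\lesssim\exp(-N^\ve)$, we have $\|L^R\|_{L^\infty_tY}\la N^{-\sigma}$ for all such $R$.
\end{proposition}

\begin{proof}
Only $O(N^2)$ different functions $L^R$ occur. Fix one of them. Replace the vector $g=(g_k)_{N_-<|k|\le R}$ by a deterministic vector of $\ell^2$ norm at most one, and call the resulting solution $L$. By \eqref{ck} and Lemma~\ref{lem:energy}, $L$ and $\partial_tL$ are regular, and
\[
 \cE(L)^{\frac12}\lesssim N_-^{-1-\sigma}.
\]
Bernstein's inequality gives $\|L\|_{L^\infty_tY}\la N^{-\sigma}$, where we normalize the second component to have mean zero.

At a fixed point $(t,x)$, the numbers $L^R_1$ and $N^{1/2}L^R_2$ are real-linear functionals of $g$, and we have just bounded their norms. They are therefore centered Gaussians with standard deviation $\la N^{-\sigma}$. The probability that one of them exceeds $N^\ve$ times this bound is $\lesssim\exp(-N^{2\ve}/2)$.

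Outside an event of probability $\lesssim e^{-N}$ we have $\|g\|_{\ell^2}\le N^2$. Then $L^R$ is Lipschitz in $(t,x)$ with constant $O(N^C)$. It is thus enough to control $L^R$ on a net of $O(N^{C'})$ points, and the union bound finishes the proof.
\end{proof}

\section{Almost sure local well-posedness}\label{sec:proof}

We begin with one deterministic step of the iteration.

\begin{proposition}\label{prop:step}
Let $N$ be sufficiently large and let $U$ be admissible at frequency $N$. Let $W$ be a $\Lambda$-regular solution of $\cL W=-E^\flat$ with
\[
 \|W\|_{L^\infty_tY}+\|E^\flat\|_{L^1_tX}\le\fe\le N^{-\frac32-\delta}.
\]
Let $Q$ be given by Proposition~\ref{prop:nf}, and put $U^+=U+P_{\le N_+}(W+Q)^\sharp$. Then at each time, and for $\frac12\le\gamma\le\sigma$,
\begin{align}
 \|\eta^+-\eta\|_{C^\gamma}+\|(V^+,B^+)-(V,B)\|_{C^{\gamma-1/2}}&\la N^\gamma\fe,\label{st1}\\
 \|(E_1^+,E_2^+-B^+E_1^+)\|_X&\la N\rho\fe^2+N\fe\|E^\flat\|_X .\label{st2}
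\end{align}
\end{proposition}

\begin{proof}
Let $\Xi=U^+-U$. The pair $(W+Q)^\sharp$ and its time derivative are $\Lambda$-regular. Hence $\Xi-(W+Q)^\sharp$ and its time derivative are negligible. Consider the states $U_\theta=U+\theta\Xi$ for $0\le\theta\le1$. Write $W=(h,u)$, and let $(h',u_\theta)$ be the good unknown of $\Xi$ at $U_\theta$. Up to negligible terms,
\[
 h'=h+Q_1,\qquad u_\theta=u+Q_2-(B_\theta-B)h' .
\]
We have $\|h'\|_{C^\gamma}\la N^\gamma\fe$. In particular $\|\eta_\theta\|_{C^{3/2+\ve}}\le2K$, so Lemma~\ref{lem:ell} applies to $\eta_\theta$, and all functions below are regular.

As long as $\|(V_\theta,B_\theta)\|_{C^{1+\ve}}\le2K$ and $\|B_\theta-B\|_{L^\infty}\le N^{-1/2}$, we have $\|u_\theta\|_{L^\infty}\la N^{-1/2}\fe$. Then \eqref{vdot} and \eqref{Gbound} give $\|(\dot V,\dot B)\|_{L^\infty}\la N^{1/2}\fe$, and so
\[
 \|(\dot V,\dot B)\|_{C^{\gamma-1/2}}\la N^\gamma\fe .
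\]
This improves both assumptions. By continuity they hold for all $\theta\in[0,1]$, and \eqref{st1} follows.

Together with \eqref{shape}, these bounds show that
\begin{gather*}
 \|(h',u_\theta)-W\|_Y\la N\fe^2,\qquad\|\nabla\eta_\theta-\nabla\eta\|_{L^\infty}\la N\fe,\\
 \|(G_\theta-G)f\|_{L^\infty}+\|(\cD_\theta-\cD)f\|_{L^\infty}\la N^2\fe\|f\|_{L^\infty}
\end{gather*}
for regular $f$. Each of these is a relative change by $N\fe\le N^{-1/2}$. With $b_\theta=\cD_\theta u_\theta$, we also have from \eqref{vdot}
\[
 |\dot B-b_\theta|+|\dot V-(\nabla u_\theta-b_\theta\nabla\eta_\theta)|\la\fe .
\]
We insert all this into \eqref{Fddot}, whose terms have size $\la N^{3/2}\fe^2$ in $Y$, and obtain
\begin{equation}\label{quad}
 \bigl\|\tfrac12(\ddot F_1,\ddot F_2-B\ddot F_1)-\cR(W)\bigr\|_Y\la N\fe^2 .
\end{equation}
Here we have also replaced $B_\theta$ by $B$, which costs $N^{5/2}\fe^3\le N\fe^2$.

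By Taylor's formula,
\[
 E^+=E+(\partial_t\Xi-d_\Xi F)-\int_0^1(1-\theta)\ddot F\,d\theta .
\]
By \eqref{linid}, \eqref{quad} and $\cL W=-E^\flat$, the pair $(E_1^+,E_2^+-BE_1^+)$ equals
\[
 \cL Q-\cR(W)+(0,h'\,d_EB)
\]
up to an error $\la N\fe^2$ in $X$. The last term has $X$ norm $\la N\fe\|E^\flat\|_X$, and Proposition~\ref{prop:nf} bounds the rest. Finally, replacing $B$ by $B^+$ changes the $X$ norm by $\la N\fe\|E_1^+\|_{L^\infty}$. This proves \eqref{st2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Since the fluid starts from rest, it suffices to work on $[0,T]$. The solutions extend to negative times with $\eta$ even and $\psi$ odd in $t$. Take $N_0$ large, depending on $K$, and put
\[
 N_n=N_0^{(1+\ve)^n}\quad(n\ge-1),\qquad T=N_0^{-3-3\delta}.
\]

\emph{Step 1: The iteration.} We construct curves $U_n$ that are admissible at frequency $N_n$ and depend measurably on the $g_k$ with $|k|\le N_{n-1}$ only. The residual $E_n$ and the error in the data,
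\[
 J_n=U_n(0)-(\eta^\omega_{\le N_{n-1}},0),
\]
will satisfy
\begin{equation}\label{ind}
 r_n:=\|E_n^\flat\|_{L^1_tX}+\|J_n\|_Y\le N_n^{-2-3\delta}.
\end{equation}
Here $\flat$ refers to $U_n$, and $Y$ refers to $N=N_n$. Moreover, the left side of \eqref{adm1} will be at most $K-1+\sum_{0\le j<n}N_j^{-\delta/2}$, which is less than $K$.

We restrict to the event that $\|\eta^\omega_{\le N_{-1}}\|_{C^{3/2+\ve}}\le K-1$, and start from the constant curve $U_0=(\eta^\omega_{\le N_{-1}},0)$. Then $J_0=0$ and $E_0=(0,\eta^\omega_{\le N_{-1}})$. All requirements hold by the choice of $T$.

Suppose that $U_n$ has been constructed, and let $N=N_n$. Let $W$ solve
\begin{equation}\label{Wn}
 \cL W=-E_n^\flat,\qquad W(0)=(\eta^\omega_{\le N_n}-\eta^\omega_{\le N_{n-1}},0)-J_n,
\end{equation}
where $\cL$ is the linearized operator at $U_n$. Then $W=L^N+W'$, where $W'$ has data $-J_n$ and source $-E_n^\flat$. The new modes are independent of $U_n$. We may therefore apply Proposition~\ref{prop:gauss} conditionally, and we discard its exceptional event. To $W'$ we apply Proposition~\ref{prop:lin}. It follows that $W$ is $\Lambda$-regular and that Proposition~\ref{prop:step} applies with
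\begin{equation}\label{esize}
 \fe\la N^{-\sigma}+N^{\frac12}r_n\lesssim N^{-\frac32-2\delta}.
\end{equation}
We set $U_{n+1}=U^+$.

By \eqref{st1}, the left side of \eqref{adm1} increases by at most $N^{-\delta/2}$. By \eqref{st2} and \eqref{adm2},
\[
 \|E_{n+1}^\flat\|_{L^1_tX}\la N\fe^2,\qquad\|E_{n+1}^\flat\|_{L^\infty_tX}\la N^4\fe^2+N^2\fe .
\]
The second norm is thus at most $N_{n+1}$. Up to a negligible term, the new error in the data is
\[
 J_{n+1}=Q(0)+\bigl(0,\ B_n(0)(W_1+Q_1)(0)\bigr).
\]
Since $\psi_n(0)$ is the second component of $J_n$, we have $\|B_n(0)\|_{L^\infty}\la N^{1/2}r_n$. Altogether,
\begin{equation}\label{rec}
 r_{n+1}\la N\fe(\fe+r_n).
\end{equation}
By \eqref{esize}, this gives $r_{n+1}\la N^{-2-4\delta}$. So \eqref{ind} holds for $n+1$ if $\ve$ is small and $N_0$ is large. This closes the induction.

The discarded events have total probability at most
\[
 \mathbb P\Bigl(\sup_R\|\eta^\omega_{\le R}\|_{C^{3/2+\ve}}>K-1\Bigr)+C\sum_{n\ge0}\exp(-N_n^\ve).
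\]
This is arbitrarily small if we first choose $K$ and then $N_0$ large. It therefore suffices to prove (i) and (ii) outside these events.

\emph{Step 2: The limit.} By \eqref{st1} and \eqref{esize}, uniformly in time,
\begin{equation}\label{cauchy}
 \|\eta_{n+1}-\eta_n\|_{C^{\sigma'}}+\|(V_{n+1},B_{n+1})-(V_n,B_n)\|_{C^{\sigma'-1/2}}\lesssim N_n^{-(\sigma-\sigma')/2}.
\end{equation}
Hence $\eta_n$, $V_n$ and $B_n$ converge in these norms, and $\nabla\psi_n=V_n+B_n\nabla\eta_n$ converges in $C^{1/2}$. Call the limit $U=(\eta,\psi)$. By \eqref{weak} we may pass to the limit in $G(\eta_n)\psi_n=B_n-V_n\cdot\nabla\eta_n$. Thus the limit of $(V_n,B_n)$ is the velocity of $U$, and $F(U_n)\to F(U)$ uniformly. Since $r_n\to0$, the curve $U$ has the required data and solves \eqref{ww} modulo a function of time in the second equation. We remove this function by choosing the mean of $\psi$. The right side of \eqref{ww} is continuous, so the solution is classical.

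\emph{Step 3: The truncated data.} Let $R\ge N_0$, and choose $m$ with $N_{m-1}<R\le N_m$. We run the same iteration with $\eta^\omega_{\le R}$ in place of $\eta^\omega$. It produces the same curves $U_0,\dots,U_m$. At step $m$ the Gaussian term is $L^R$, which Proposition~\ref{prop:gauss} bounds on the same event. At later steps there is no Gaussian term. All estimates of Steps 1 and 2 thus remain valid. We obtain a solution $(\eta_R,\psi_R)$ with data $(\eta^\omega_{\le R},0)$. By \eqref{cauchy}, its distance from $U$ in the norms of (ii) is $O(N_m^{-(\sigma-\sigma')/2})$. The second equation of \eqref{ww} then gives $\psi_R\to\psi$ uniformly. This proves (ii).

For $n>m$ we may take $\fe\la N^{1/2}r_n$, and \eqref{rec} becomes
\[
 r_{n+1}\la N_n^2r_n^2 .
\]
Suppose that $r_n\le N_n^{-j}$ for all large $n$, where $j\ge2+3\delta$. Since $\ve$ is small, it follows that $r_n\le N_n^{-j-\delta}$ for all large $n$. Hence $r_n$ decays faster than any power of $N_n$. The same is true of $U_{n+1}-U_n$, which has frequencies $\le2N_{n+1}$. So $(\eta_R,\psi_R)$ is smooth in $x$, and by \eqref{ww} also in $t$.

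Finally, let $\Xi$ be the difference of two smooth solutions with the same data, and linearize at one of them. By \eqref{linid}, Taylor's formula, and interpolation with the $H^{20}$ norm,
\[
 \|\cL\,\Xi^\flat\|_{L^2\times\dot H^{1/2}}\lesssim\|\Xi\|_{H^{10}}^2\lesssim\|\Xi\|_{L^2}\lesssim\cE(\Xi^\flat)^{\frac12},
\]
with constants that depend on the two solutions. The proof of \eqref{energy} applies at any smooth solution, with $\rho=1$. Gronwall's inequality gives $\cE(\Xi^\flat)=0$, and the second equation of \eqref{ww} determines the mean of $\psi$. This proves the uniqueness in (i) and completes the proof.
\end{proof}

\end{document}
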